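\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cor}{{\bf k}}
\newcommand{\Der}{\mathsf{D}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\dT}{\dot T^*}
\newcommand{\SSi}{\mathrm{SS}}
\newcommand{\dSS}{\dot{\mathrm{SS}}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\rhom}{\mathrm{R}\mathscr{H}\!om}
\newcommand{\muhom}{\mu hom}
\newcommand{\mush}{\mu sh}
\newcommand{\rsect}{\mathrm{R}\Gamma}
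\newcommand{\mic}{\mathfrak{m}}
\newcommand{\shg}{\mathcal{G}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tw}{\widetilde}
\newcommand{\tone}{\xrightarrow{+1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\enum}{\end{enumerate}}

\title{Sheaf quantization of homogeneous symplectic isomorphisms
and applications to cosphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ and $N$ be connected manifolds, either of dimension at least $4$ or
compact of dimension $3$, and let $\phi\colon\dT M\to\dT N$ be a homogeneous
symplectic isomorphism between their punctured cotangent bundles. We prove
that the graph of $\phi$ is, outside the zero-section, the microsupport of a
simple sheaf on $N\times M$. Modulo local systems, this kernel is invertible,
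and it is unique up to a shift and a twist of rank one. This removes the
assumption $\phi_0=\id$ from the quantization theorem of Guillermou, Kashiwara
and Schapira. Examples in every dimension $\geq3$ show that the words
``modulo local systems'' cannot be omitted. As applications, the category of
sheaves modulo local systems depends only on the contact manifold $S^*M$, and
all contact transformations of these cosphere bundles preserve Maslov classes.
\end{abstract}

\section*{Introduction}

Let $\dT M$ be the cotangent bundle of a manifold $M$ minus its zero-section.
Kashiwara and Schapira showed in \cite[\S 7.2]{KS} that homogeneous symplectic
transformations act on sheaves, locally on $\dT M$. Following ideas of
Tamarkin \cite{Ta}, Guillermou, Kashiwara and Schapira made this action global
for isotopies \cite[Th.~3.7]{GKS}: if $\{\phi_t\}$ is a family of homogeneous
symplectic automorphisms of $\dT M$ \emph{with $\phi_0=\id$}, then the graph of
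$\phi_t$ is the microsupport of an invertible kernel on $M\times M$.

Their kernel is a deformation of the constant sheaf on the diagonal, so the
method reaches only the identity component of the contact group of
$S^*M=\dT M/\R_{>0}$. Asano, Ike, Kuo and Li \cite{AIKL} have since quantized
the transformations which are $C^0$-close to the identity. For a general
transformation, the results of Guillermou \cite{Gu} and of Nadler and Shende
\cite{NS} give a kernel in the stack of microlocal sheaves, provided that two
characteristic classes vanish. However, a section of this stack on a Legendrian
need not come from a sheaf with the same microsupport. There are further
obstructions, attached to Reeb chords.

In this paper we consider an \emph{arbitrary} homogeneous symplectic
isomorphism $\phi\colon\dT M\to\dT N$, that is, an arbitrary contact
transformation $S^*M\to S^*N$ preserving the coorientations. The manifolds are
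connected and are not assumed to be diffeomorphic. We suppose that
$\dim M\geq4$, with no condition at infinity, or that $M$ is compact of
dimension $3$. Our main result, Theorem~\ref{th:main}, says that all the
obstructions vanish: there is a simple sheaf $K$ on $N\times M$ whose
microsupport outside the zero-section is the graph of $\phi$. Modulo local
systems, $K$ is unique up to a shift and a twist of rank one. It induces an
equivalence
\[
\Der(\cor_M)/\Loc(M)\simeq\Der(\cor_N)/\Loc(N)
\]
which transforms microsupports by $\phi$. In particular, a family $\{\phi_t\}$
can be quantized whatever $\phi_0$ may be (Corollary~\ref{cor:family}).

One would like $K$ to be invertible, as it is for an isotopy. This stronger
statement is false. For each $n\geq3$ we give a contact transformation of
$S^*(\Sph^{n-1}\times\Sph^1)$ none of whose quantizations is invertible or has
finite-dimensional stalks (Proposition~\ref{prop:counter}). We do not settle
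the existence of $K$ for surfaces, where its unicity fails, nor for general
open $3$-manifolds, where we prove only unicity.

The main step is to quantize the image by $\phi$ of one cotangent fiber. We
start from Guillermou's doubling, a sheaf whose microsupport consists of two
nearby copies of this Lagrangian, and we push one copy to infinity by the
conjugate of a geodesic flow of $M$. The obstructions are microlocal. Hence
they can be computed on $M$, where they are expressed by the cohomology of loop
spaces and vanish for degree reasons. The idea of extending a doubling by
obstruction theory appears in the work of Ike and Kuwagaki \cite{IK}, and the
triangle with which we compute is the Sato--Sabloff sequence of Kuo and Li
\cite{KL}. The degree argument has a well-known analogue in Floer theory, where
positivity of the indices of Reeb orbits makes invariants independent of the
filling (see \cite{La} and the references there).

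\section{Microlocal sheaves and isotopies, after \cite{KS,GKS,Gu}}

Manifolds are of class $C^\infty$, countable at infinity and without boundary.
We fix a non-zero commutative ring $\cor$ of finite global dimension. We write
$\Der(\cor_X)$ for the unbounded derived category of sheaves on $X$, regarded as
a stable $\infty$-category, and we call its objects sheaves. For the use of the
results of \cite{KS} in this setting, see \cite{RS,NS}. The convolution of
kernels is denoted by $\circ$.

\subsection{Microsupport and local systems}

Set $\dSS(F)=\SSi(F)\cap\dT X$. For a closed conic subset $S$ of $\dT X$, let
$\Der_S(\cor_X)$ be the subcategory of those $F$ with $\dSS(F)\subset S$. It is
stable under limits and colimits, and its inclusion has a left adjoint
\cite[Prop.~3.4]{GV}. We say that $S$ is \emph{compact at infinity} if
$S/\R_{>0}$ is compact.

The category $\Loc(X)=\Der_\emptyset(\cor_X)$ consists of the sheaves with
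locally constant cohomology; we call them local systems. We say that $F$ is
\emph{reduced} if $\RHom(F,L)=0$ for all $L\in\Loc(X)$. Every $F$ fits in a
triangle
\begin{equation}\label{eq:red}
F^{\rm red}\to F\to P(F)\tone
\end{equation}
with $F^{\rm red}$ reduced and $P(F)\in\Loc(X)$. A morphism of reduced sheaves
whose cone is a local system is an isomorphism.

\begin{lemma}\label{le:oim}
Let $q\colon X\times Y\to Y$ be the projection and let
$H\in\Der(\cor_{X\times Y})$. Assume that $Y$ is covered by open sets $V$ for
which there is a compact $C\subset X$ with $\SSi(H)\subset T^*X\times T^*_YY$
over $(X\setminus C)\times V$. If $(y;\eta)\in\dSS(\RR q_*H)$, then
$(x,y;0,\eta)\in\SSi(H)$ for some $x$.
\end{lemma}
\begin{proof}
Take for $V$ a ball and replace $C$ with a compact neighborhood. By
\cite[Cor.~1.6]{GKS}, $H$ is an inverse image from $X$ near the closure of
$(X\setminus C)\times V$. Hence $H_{(X\setminus C)\times V}$ has a constant
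direct image on $V$, and the microsupport of $H_{C\times V}$ is contained in
$\SSi(H)\cup(T^*X\times T^*_YY)$. Apply the estimate for proper direct images
to the latter sheaf.
\end{proof}

\subsection{Simple sheaves (\cite[\S 7.5]{KS}, \cite{Gu})}

Let $\mush_X$ be the stack on $\dT X$ associated with
$\Omega\mapsto\Der(\cor_X;\Omega)$, and let $\mic(F)$ be the section defined by
a sheaf $F$. The morphisms of this stack are given by $\muhom$ (see \cite{NS}).
For two sheaves, or two sections of $\mush_X$, we set
\[
\RHom^\mu(F,G)=\rsect(\dT X;\muhom(F,G)).
\]
A morphism is \emph{invertible along} $S\subset\dT X$ if the microsupport of
its cone does not meet $S$.

Let $\Lambda$ be a closed connected conic Lagrangian submanifold of $\dT X$. A
\emph{simple section along} $\Lambda$ is a global section of $\mush_X$ which is
supported by $\Lambda$ and simple at each point of $\Lambda$. For such a
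section, $\muhom(\shg,\shg)\simeq\cor_\Lambda$. We use the two following
theorems.

\begin{theorem}[{\cite[\S 11]{Gu}}]\label{th:simple}
Locally on $\Lambda$, simple sections exist and are unique up to a shift. The
shift obtained by continuation along a loop is, up to sign, its Maslov index.
If the Maslov class of $\Lambda$ is zero and $w_2(T\Lambda)$ is the inverse
image of $w_2(TX)$, then there is a simple section along $\Lambda$. Two simple
sections differ by a shift and the tensor product with a locally free
$\cor_\Lambda$-module of rank one.
\end{theorem}

\begin{theorem}[Doubling; {\cite{Gu}, \cite{NS}, \cite[Th.~4.1]{KL}}]
\label{th:doubling}
Assume that $\Lambda$ is compact at infinity and let $\shg$ be a simple section
along $\Lambda$. There are a small push-off $\Lambda'$ of $\Lambda$, disjoint
from $\Lambda$, and a sheaf $F$ with $\dSS(F)=\Lambda\sqcup\Lambda'$, simple
along both components, such that $\mic(F)\simeq\shg$ near $\Lambda$.
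\end{theorem}

The genericity or analyticity assumed in these references is achieved by a
small isotopy of $\Lambda$, which is harmless by Theorem~\ref{th:GKS} below.

\subsection{Contact transformations (\cite[\S\S 7.1, 7.2]{KS})}\label{sec:qct}

For a homogeneous symplectic isomorphism $\phi\colon\dT M\to\dT N$, set
\[
\Lambda_\phi=\{(\phi(p),p^a);\ p\in\dT M\},
\]
where $a$ is the antipodal map. This is a closed conic Lagrangian submanifold of
$\dT(N\times M)$, and $\Lambda_\phi/\R_{>0}$ is proper over $M$ and over $N$.
We denote by $q_N$ and $q_M$ the projections of $N\times M$.

A germ of simple kernel along $\Lambda_\phi$ defines a local equivalence
between $\mush_M$ and $\mush_N$, called a quantized contact transformation. A
simple section $\shm$ along $\Lambda_\phi$ defines an equivalence of stacks
\begin{equation}\label{eq:Phi}
\Phi\colon\phi_*\mush_M\simeq\mush_N
\end{equation}
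which is locally of this form (see also \cite{NS}). Indeed, the sheaf
$\muhom(\shm,\rhom(q_M^{-1}A,q_N^!B))$ on $\Lambda_\phi$ depends only on
$\mic(A)$ and $\mic(B)$. As a functor of $\mic(B)$, it is locally corepresented
by the transform of $\mic(A)$, and corepresenting objects glue.

\subsection{Hamiltonian isotopies (\cite[\S 3]{GKS})}

\begin{theorem}[{\cite[Prop.~3.2, Th.~3.7, Rem.~3.9, Prop.~3.12]{GKS}}]
\label{th:GKS}
Let $U$ be an open interval or an open ball, and let $\{\chi_u\}_{u\in U}$ be a
smooth family of homogeneous symplectic automorphisms of $\dT X$ with
$\chi_{u_0}=\id$. Let $\Lambda\subset\dT(X\times X\times U)$ be the associated
conic Lagrangian. There is a unique
$E\in\Der_\Lambda(\cor_{X\times X\times U})$ with $E_{u_0}\simeq\cor_\Delta$.
It is invertible relatively to $U$, and both projections of its support to
$X\times U$ are proper. For a closed conic subset $S$ of $\dT X$, the
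restriction
$\Der_{\Lambda\circ S}(\cor_{X\times U})\to\Der_S(\cor_X)$ to $u_0$ is an
equivalence, with inverse $E\circ\cdot$.
\end{theorem}

If $S$ is a Lagrangian submanifold, simple sheaves correspond to simple sheaves
under this equivalence \cite[\S 7.5]{KS}.

\section{Deformation by a positive flow}\label{sec:flow}

Let $h\colon\dT X\to\R_{>0}$ be a smooth function, homogeneous of degree one,
whose Hamiltonian flow $\{\rho_s\}_{s\in\R}$ is complete. Let $E$ be its
quantization and set $T_sF=E_s\circ F$. The functors $T_s$ also act on sections
of $\mush_X$. For $a\leq b$ there are \emph{continuation morphisms}
$T_a\to T_b$, compatible with the isomorphisms $T_sT_t\simeq T_{s+t}$. An
inequality $h\leq h'$ gives in the same way morphisms $T_s\to T'_s$ for
$s\geq0$, and all these morphisms are transitive
(\cite[Prop.~4.8]{GKS}, \cite[\S 3]{Ku}).

Suppose that $h=|\xi|$ for a complete Riemannian metric, and set
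$U_\delta=\{(x,y);\,d(x,y)<\delta\}$. For small $\delta>0$ one has
\begin{equation}\label{eq:geod}
E_\delta\simeq\cor_{U_\delta}\otimes q_2^{-1}\omega_X
\end{equation}
over any given relatively compact open subset of $X$, and everywhere if the
metric has bounded geometry (\cite[Ex.~3.10]{GKS}, \cite{PS}). The continuation
morphisms are then given by the Thom class of the diagonal and by the
inclusions of the sets $U_\delta$.

The next lemma is essentially in \cite{Ku,KL}. We prove it because our sheaves
do not have compact support.

\begin{lemma}\label{le:sato}
Let $F,G\in\Der(\cor_X)$ and set $A(s)=\RHom(T_sF,G)$. In {\rm(i)} and
{\rm(ii)}, assume that $\dSS(F)$ is compact at infinity.
\bnum
\item If $\rho_s(\dSS(F))\cap\SSi(G)=\emptyset$ for all $s\in[a,b[$, then
$A(b)\to A(a)$ is an isomorphism.
\item There is a distinguished triangle
\[
\colim_{\delta\to0^+}A(s+\delta)\to A(s)\to\RHom^\mu(T_sF,G)\tone.
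\]
\item For $s>0$, the morphism $F\to T_sF$ is zero in $\Der(\cor_X;p)$ for every
$p\in\dT X$.
\item If $F$ is reduced, then $\colim_{j\to+\infty}T_jF=0$.
\enum
\end{lemma}
\begin{proof}
(i) Let $p$ and $q$ be the projections of $X\times\R$, let $\tau$ be the
variable dual to $s$, and set $H=\RR q_*\rhom(E\circ F,p^!G)$. We have
$\tau=-h<0$ on $\dSS(E\circ F)$ and $\tau=0$ on $\SSi(p^!G)$. By
\cite[Prop.~5.4.14]{KS} and Lemma~\ref{le:oim}, $H$ is locally constant near
$[a,b[$. The continuation morphism is induced by
$\cor_{[a,b]}\to\cor_{\{b\}}$. Hence the cone of $A(b)\to A(a)$ is
$\RHom(\cor_{[a,b[},H)$, which is zero.

\smallskip\noindent
(ii), (iii) In (ii) we may take $s=0$. For small $\delta$, the sheaves
$T_\delta F$ then depend only on $h$ near $\dSS(F)$. For any $F$, their
restrictions near a point $x$ depend only on $h$ near $\dT_xX$
\cite[Lem.~3.3]{GKS}. In both cases we may thus assume that $h=|\xi|$ outside a
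compact subset of $X$, for a complete metric of bounded geometry \cite{Gr}.
Then $C^{-1}|\xi|\leq h\leq C|\xi|$ for some $C$, so the systems
$\{T_\delta\}_{\delta\to0^+}$ defined by $h$ and by $|\xi|$ are interleaved.
We are reduced to $h=|\xi|$.

Set $H'=\rhom(q_2^{-1}F,q_1^{-1}G)$ on $X\times X$. By \eqref{eq:geod} we have
$\rhom(T_\delta F,G)\simeq\RR q_{1*}\rsect_{U_\delta}H'$, and the colimit of
these sheaves is $H'|_\Delta$. Sato's triangle \cite[\S\S 4.3, 4.4]{KS} becomes
\[
\colim_{\delta\to0^+}\rhom(T_\delta F,G)\to\rhom(F,G)\to
\RR\dot\pi_*\muhom(F,G)\tone,
\]
where $\dot\pi\colon\dT X\to X$ is the projection. A morphism which factors
through $F\to T_\delta F$ therefore vanishes in $\muhom$, and (iii) follows. If
$\dSS(F)$ is compact at infinity, the system is constant outside a compact
subset of $X$. Then $\rsect(X;\cdot)$ commutes with its colimit, which gives
(ii).

\smallskip\noindent
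(iv) The colimit $F_\infty$ is reduced and $F_\infty\to T_1F_\infty$ is an
isomorphism. By (iii), $F_\infty$ is a local system. Hence it is zero.
\end{proof}

We shall often use (i) and (ii) in the following form.
\begin{equation}\label{eq:jumps}
\parbox{0.82\textwidth}{If $\rho_s(\dSS(F))$ meets $\SSi(G)$ for only finitely
many $s\in[a,b[$, then the cone of $A(b)\to A(a)$ is an iterated extension of
the corresponding complexes $\RHom^\mu(T_sF,G)$.}
\end{equation}

Define a functor $W$ by the triangle $WF\to F\to T_1F\tone$. By (iii),
\begin{equation}\label{eq:SSW}
\dSS(WF)=\dSS(F)\cup\rho_1(\dSS(F)).
\end{equation}

\begin{lemma}\label{le:W}
Let $F_1,F_2$ be sheaves such that the sets $S_i=\dSS(F_i)$ are compact at
infinity and $\rho_s(S_1)\cap S_2=\emptyset$ for $0<|s|\leq1$. The morphisms
$WF_i\to F_i$ are invertible along $S_1\cap S_2$, and microlocalization along
this set gives an isomorphism $\RHom(WF_1,WF_2)\simeq\RHom^\mu(F_1,F_2)$.
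\end{lemma}
\begin{proof}
The first assertion is clear. Lemma~\ref{le:sato}~(i) gives
$\RHom(T_sWF_1,F_2)=0$ for $s=-1$ and for small $s>0$. The first vanishing
yields $\RHom(WF_1,WF_2)\simeq\RHom(WF_1,F_2)$. By the second and
Lemma~\ref{le:sato}~(ii), this complex is
$\RHom^\mu(WF_1,F_2)\simeq\RHom^\mu(F_1,F_2)$.
\end{proof}

\section{Quantization of Lagrangians with chords of high degree}

We keep the notations of Section~\ref{sec:flow}. Let $\Sigma\subset\dT X$ be a
connected conic Lagrangian submanifold, compact at infinity, and let $\shg$ be
a simple section along $\Sigma$. Set
\[
\Sigma_s=\rho_s(\Sigma),\qquad \shg_s=T_s\shg,\qquad
J(\ell)=\RHom^\mu(\shg_\ell,\shg)\simeq\RHom^\mu(\shg_{s+\ell},\shg_s).
\]
For an integer $e$ we consider the hypothesis
\[
({\rm H}_e)\qquad
\left\{\parbox{0.72\textwidth}{each bounded interval contains only finitely
many $\ell$ with $\Sigma_\ell\cap\Sigma\neq\emptyset$, and
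$J(\ell)\in\Der^{\geq e}(\cor)$ for all $\ell>0$.}\right.
\]

\subsection{Unicity}

\begin{proposition}\label{prop:uniq}
Assume $({\rm H}_2)$. Let $Q,Q'$ be reduced sheaves with
$\mic(Q)\simeq\mic(Q')\simeq\shg$. Then $Q\simeq Q'$ and
$\tau^{\leq0}\RHom(Q,Q)\simeq\cor\cdot\id$.
\end{proposition}
\begin{proof}
Set $A(s)=\RHom(T_sQ,Q')$. By Lemma~\ref{le:sato}~(iv), $\lim_jA(j)=0$. Hence,
for $\delta>0$, $A(\delta)$ is the limit of the cones of $A(j)\to A(\delta)$.
By \eqref{eq:jumps} these cones lie in $\Der^{\geq2}$, and so does $A(\delta)$.
By Lemma~\ref{le:sato}~(ii), the morphism
$\RHom(Q,Q')\to\RHom^\mu(Q,Q')\simeq\rsect(\Sigma;\cor)$ is an isomorphism in
degrees $\leq0$. In particular there is a morphism $Q\to Q'$ invertible along
$\Sigma$. Its cone is a local system, so it is an isomorphism.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{th:leg}
Assume $\cor=\Z$ and $({\rm H}_3)$. Then there is a sheaf $Q$ with
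$\dSS(Q)=\Sigma$ and $\mic(Q)\simeq\shg$.
\end{theorem}
\begin{proof}
Let $F$ be given by Theorem~\ref{th:doubling} and set
$S=\dSS(F)=\Sigma\sqcup\Sigma'$. The flow is transverse to the compact
Legendrian $S/\R_{>0}$. After multiplying $h$ by a small generic constant, we
may assume that
\begin{equation}\label{eq:short}
\rho_s(S)\cap S=\emptyset\quad\text{for }0<|s|\leq3,
\end{equation}
and that the $\Sigma_j$, $j\in\Z$, are pairwise disjoint.

\medskip\noindent
(A) The elementary piece. By Lemma~\ref{le:W}, $\End(WF)\simeq\Z\times\Z$, the
two factors corresponding to $\Sigma$ and $\Sigma'$. Let $WF=G\oplus G'$ be the
resulting decomposition, so that $\End(G)=\Z$. Set $B(s)=\RHom(T_sG,G)$.
By \eqref{eq:short} and Lemma~\ref{le:sato}~(i), $\RHom(T_sWF,F)=0$ for
$-2\leq s\leq-1$ and for $0<s\leq2$. Since $B(s)$ is a summand of
$\RHom(T_sWF,WF)$, we get
\begin{equation}\label{eq:B0}
B(-1)=0,\qquad B(s)=0\quad\text{for }1<s\leq2.
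\end{equation}
In particular the continuation morphism $G\to T_1G$ is zero.

The sheaf $WF$ is simple along the connected sets $\Sigma_1$ and
$\rho_1(\Sigma')$. Each of them is thus contained in the microsupport of one
summand and disjoint from that of the other. If $\Sigma_1$ did not meet
$\SSi(G)$, we would have $\dSS(G)\subset\Sigma\cup\rho_1(\Sigma')$. Then
Lemma~\ref{le:sato}~(i) would give $B(0)\simeq B(-1)=0$, which is absurd. For
the same reason $\rho_1(\Sigma')\subset\SSi(G')$. Therefore
\begin{equation}\label{eq:mG}
\mic(G)\simeq\shg_0\oplus\shg_1[-1].
\end{equation}
Set $G_j=T_jG$. By \eqref{eq:B0} and Lemma~\ref{le:sato}~(ii),
$B(1)\simeq\RHom^\mu(\shg_1,\shg_1[-1])$. Hence there are morphisms
$d_j\colon G_j\to G_{j-1}[1]$ which are invertible along $\Sigma_j$.

\medskip\noindent
(B) Vanishing of the obstructions. We claim that
\begin{equation}\label{eq:obs}
\RHom(G_j,G_i)\simeq B(j-i)\in\Der^{\geq3}\quad\text{for }j\geq i+2.
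\end{equation}
We know that $B(2)=0$. Let $s\geq3$. The morphism $B(s)\to B(s-1)$ is zero
because $G\to T_1G$ is zero, so $B(s)[1]$ is a summand of its cone. By
\eqref{eq:jumps} and \eqref{eq:mG}, this cone is an iterated extension of
complexes
\[
\RHom^\mu(T_tG,G)\simeq J(t+1)[1]\oplus J(t)^{\oplus2}\oplus J(t-1)[-1],
\qquad t\geq2.
\]
They lie in $\Der^{\geq2}$ by $({\rm H}_3)$, and \eqref{eq:obs} follows.

\medskip\noindent
(C) Gluing. Set $Q_0=0$ and $Q_1=G_0$. We construct inductively triangles
\[
Q_j\to Q_{j+1}\to G_j\xrightarrow{u_j}Q_j[1]\qquad(j\geq1)
\]
such that $\mic(Q_j)\simeq\shg_0\oplus\shg_j[-1]$. Suppose that $Q_j$ is
constructed. The obstruction to lifting $d_j$ along $Q_j[1]\to G_{j-1}[1]$ lies
in $\Hom(G_j,Q_{j-1}[2])$. This group is zero by \eqref{eq:obs}, since
$Q_{j-1}$ is an iterated extension of $G_0,\dots,G_{j-2}$. Let $u_j$ be a lift.
As $\SSi(Q_{j-1})$ does not meet $\Sigma_j$, the morphism $u_j$ is invertible
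along $\Sigma_j$. Hence $Q_{j+1}$ has the required microlocalization.

We set $Q=\colim_jQ_j$. The sets $\Sigma_j$ may accumulate everywhere, so we
still have to show that they do not contribute to $\SSi(Q)$. We do this by
computing $WQ$.

\medskip\noindent
(D) A cancellation. Let $j\geq2$. The sheaf $WQ_j$ is simple along
$\dSS(WQ_j)=\Sigma_0\cup\Sigma_1\cup\Sigma_j\cup\Sigma_{j+1}$. Since
$G_j\to T_1G_j$ is zero, $WG_j\to G_j$ has a section. Let $v_j$ be the
composition
\[
G_j\to WG_j\xrightarrow{Wu_j}WQ_j[1].
\]
It is invertible along $\Sigma_j$. We claim that it is also invertible along
$\Sigma_{j+1}$.

Let $R$ be the cone of $Q_{j-2}\to Q_j$. Then
$\dSS(R)=\Sigma_{j-2}\cup\Sigma_j$, and $WQ_j\to WR$ is invertible along
$\Sigma_j$. By \eqref{eq:short}, Lemma~\ref{le:W} applies to $R[1]$ and $T_jF$,
both of which represent $\shg_j$ near $\Sigma_j$. It gives a morphism
$WR[1]\to WT_jF$ invertible along $\Sigma_j$. The composition
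\[
G_j\xrightarrow{v_j}WQ_j[1]\to WR[1]\to WT_jF\simeq T_jWF\to G_j
\]
is invertible along $\Sigma_j$. Since $\End(G_j)=\Z$, it equals $\pm\id$. Thus
$v_j$ has a left inverse. Its source and its target are both simple along
$\Sigma_{j+1}$, and the claim follows.

\medskip\noindent
(E) The microsupport of $Q$. Let $C_j$ be the cone of
$v_j[-1]\colon G_j[-1]\to WQ_j$. By (D), $\dSS(C_j)=\Sigma_0\cup\Sigma_1$.
Since $v_j$ factors through $Wu_j$, the morphism $WQ_j\to WQ_{j+1}$ factors
through $C_j$. We obtain a sequence
\[
WQ_2\to C_2\to WQ_3\to C_3\to\cdots
\]
whose colimit is $WQ$ and whose arrows are invertible along
$\Sigma_0\cup\Sigma_1$. The cones of the morphisms $C_j\to C_{j+1}$ are
therefore local systems, and so is the cone of $C_2\to WQ$. Hence
$\dSS(WQ)=\Sigma_0\cup\Sigma_1$, and $\mic(WQ)\simeq\shg$ near $\Sigma_0$. Now
\eqref{eq:SSW} gives
\[
\dSS(Q)\subset(\Sigma_0\cup\Sigma_1)\cap(\Sigma_{-1}\cup\Sigma_0)=\Sigma.
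\]
It follows that $WQ\to Q$ is invertible along $\Sigma$, so that
$\mic(Q)\simeq\shg$.
\end{proof}

\section{Quantization of homogeneous symplectic isomorphisms}

In this section $M$ and $N$ are connected manifolds of dimension $n\geq3$ and
$\phi\colon\dT M\to\dT N$ is a homogeneous symplectic isomorphism. For $x\in M$
we set $\Sigma^x=\phi(\dT_xM)$. This Lagrangian is simply connected and compact
at infinity. The spaces $M$, $N$ and $\Lambda_\phi$ have the same fundamental
group, and $\phi$ lifts to an equivariant isomorphism
$\tw\phi\colon\dT\tw M\to\dT\tw N$ over the universal coverings.

\begin{definition}
A \emph{quantization} of $\phi$ is an object $K$ of $\Der(\cor_{N\times M})$
with $\dSS(K)=\Lambda_\phi$ which is simple along $\Lambda_\phi$. A
\emph{twist} of $K$ is a sheaf $K\otimes q_M^{-1}\mathscr L[d]$, where $d\in\Z$
and $\mathscr L$ is a locally free $\cor_M$-module of rank one.
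\end{definition}

If $K$ is a quantization, then so is $K^{\rm red}$. We write
$\Pi_M=(\cor_{\Delta_M})^{\rm red}$ and $K_x=K|_{N\times\{x\}}$.

\subsection{Convolution}

\begin{lemma}\label{le:conv}
Let $K\in\Der_{\Lambda_\phi}(\cor_{N\times M})$ and $F\in\Der(\cor_M)$.
\bnum
\item We have $\dSS(K\circ F)\subset\phi(\dSS(F))$. If $K$ is a local system,
so is $K\circ F$.
\item Let $\phi'\colon\dT N\to\dT N'$ be a homogeneous symplectic isomorphism
and let $K'\in\Der_{\Lambda_{\phi'}}(\cor_{N'\times N})$. If $K$ and $K'$ are
quantizations, then $K'\circ K$ is a quantization of $\phi'\circ\phi$. If one
of them is a local system, so is $K'\circ K$.
\item $K$ is reduced if and only if all the $K_x$ are reduced. In this case
$K\circ F$ is reduced.
\enum
\end{lemma}
\begin{proof}
(i) Let $V$ be a relatively compact ball in $N$. Choose a compact $C\subset M$
such that $K$ is locally constant near the closure of $V\times(M\setminus C)$.
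There $K$ is an inverse image from $M$, so $K\circ F_{M\setminus C}$ is
constant on $V$. The convolution $K\circ F_C$ is proper and
non-characteristic, and the estimate of \cite[\S 1.6]{GKS} applies to it.

\smallskip\noindent
(ii) Over a product $V\times U\subset N'\times M$ of relatively compact balls,
cut off in the same way by a large compact subset $C$ of $N$. The sheaf
$K'\circ K_{(N\setminus C)\times U}$ is constant. The same estimate applies to
$K'\circ K_{C\times U}$, and simplicity follows from \cite[Th.~7.5.11]{KS}.

\smallskip\noindent
(iii) For $L\in\Loc(N\times M)$, the sheaf $H_L=\RR q_{M*}\rhom(K,L)$ is a
local system by Lemma~\ref{le:oim}. Its costalk at $x$ is
$\RHom(K_x,L_x)[-n]$. If all the $K_x$ are reduced, then $H_L=0$ for all $L$
and $K$ is reduced. Conversely, let $K$ be reduced, let $L_0\in\Loc(N)$ and set
$L=q_N^!L_0$. By adjunction,
\[
\RHom(H_L,H_L)\simeq\RHom(K,\rhom(q_M^{-1}H_L,L))=0.
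\]
Hence $H_L=0$ and $\RHom(K\circ F,L_0)\simeq\RHom(F,H_L)=0$. This applies in
particular to $K_x=K\circ\cor_{\{x\}}$.
\end{proof}

\subsection{Geodesic loops and unicity of the quantization}

We endow $M$ with a real analytic structure and a complete analytic metric, for
example by means of a closed analytic embedding in a Euclidean space. On
$\dT N$ we use the Hamiltonian $h=|\phi^{-1}(\cdot)|$. Its flow is conjugate to
the geodesic flow of $M$, hence complete. We shall consider the following
condition on a point $x$:
\begin{equation}\label{hyp:conj}
\parbox{0.8\textwidth}{every non-constant geodesic from $x$ to $x$ has a point
conjugate to its origin at an intermediate time.}
\end{equation}

\begin{proposition}\label{prop:loops}
Assume that there is a simple section along $\Lambda_\phi$. Then every simple
section $\shg$ along $\Sigma^x$ satisfies $({\rm H}_{n-1})$. If
\eqref{hyp:conj} holds, it satisfies $({\rm H}_n)$.
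\end{proposition}
\begin{proof}
(a) The times $\ell>0$ at which $\Sigma^x$ meets its image by the flow are the
lengths of the geodesic loops at $x$. The set $\exp_x^{-1}(x)$ is a closed
analytic subset of $T_xM$, and by Gauss's lemma the norm is constant on each of
its components. So these lengths form a locally finite set.

\smallskip\noindent
(b) We transfer the computation of $J(\ell)$ to $M$. Let $\Phi$ be as in
\eqref{eq:Phi}, and denote by $T^M_s$, $T^N_s$ the functors given by the two
flows. The equivalence $T^N_{-s}\Phi T^M_s$ is locally a quantized contact
transformation above $\phi$. It is thus locally isomorphic to $\Phi[d(s)]$ for
an integer $d(s)$, which does not depend on the point since $\dT M$ is
connected. The map $d\colon\R\to\Z$ is additive, hence zero.

As $\Sigma^x$ is simply connected, we may assume after a shift that
$\shg=\Phi(\mic(\cor_{\{x\}}))$. The simple sections $T^N_\ell\shg$ and
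$\Phi(\mic(T^M_\ell\cor_{\{x\}}))$ are locally isomorphic, hence isomorphic.
Therefore $J(\ell)\simeq\RHom^\mu(T^M_\ell\cor_{\{x\}},\cor_{\{x\}})$. Setting
$A(s)=\RHom(T^M_s\cor_{\{x\}},\cor_{\{x\}})$, we get for small $\delta>0$ a
triangle
\begin{equation}\label{eq:AJ}
A(\ell+\delta)\to A(\ell)\to J(\ell)\tone.
\end{equation}

\noindent
(c) Fix a large integer $r$. For $0<s\leq\ell+\delta$ consider the open set
\[
Y_s=\{(x_1,\dots,x_{r-1})\in M^{r-1};\ d(x_{i-1},x_i)<s/r
\text{ for }1\leq i\leq r\},
\]
where $x_0=x_r=x$. Applying \eqref{eq:geod} $r$ times, we find that the stalk
of $T^M_s\cor_{\{x\}}$ at $x$ is $\rsect_c(Y_s;\omega_{Y_s})[n]$. Hence
$A(s)\simeq\rsect(Y_s;\cor)[-n]$, and the first arrow of \eqref{eq:AJ} is the
restriction. This gives $J(\ell)\in\Der^{\geq n-1}$. Moreover
$H^{n-1}J(\ell)=0$ if $Y_{\ell+\delta}$ is connected.

\smallskip\noindent
(d) Assume \eqref{hyp:conj}. The set $Y_s$ is contained in the space $Y'_s$ of
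broken geodesic loops whose energy $r\sum_id(x_{i-1},x_i)^2$ is less than
$s^2$. Each component of $Y'_s$ contains a local minimum of the energy. Such a
minimum is a geodesic without intermediate conjugate point
\cite[\S\S 15, 16]{Mi}, so it is the constant loop. Thus $Y'_s$ is connected.
Spacing the vertices equally along a broken geodesic defines a map
$Y'_s\to Y_s$. Its restriction to $Y_s$ is homotopic to the identity, by moving
the vertices linearly in arc length. Hence $Y_s$ is connected.
\end{proof}

Let $\shm$ be a simple section along $\Lambda_\phi$. For an open subset $U$ of
$M$, let $\mathfrak Q(U)$ be the $\infty$-groupoid of pairs $(K,\iota)$, where
$K$ is a sheaf on $N\times U$ such that $K_u$ is reduced for all $u\in U$, and
$\iota$ is an isomorphism $\mic(K)\simeq\shm|_{\dT(N\times U)}$. These data are
local on $U$, so $\mathfrak Q$ is a sheaf of spaces on $M$.

\begin{proposition}\label{prop:glue}
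\bnum
\item Assume that there is a simple section $\shm$ along $\Lambda_\phi$ and
that, for one point $x\in M$, there is a sheaf $Q$ with $\dSS(Q)=\Sigma^x$ which
is simple along $\Sigma^x$. Then $\mathfrak Q(M)$ is contractible. In
particular $\phi$ has a reduced quantization.
\item Any two reduced quantizations of $\phi$ are isomorphic up to a twist.
\enum
\end{proposition}
\begin{proof}
(i) Let $U$ be a small coordinate ball containing $x$. Choose diffeomorphisms
$\psi_u$ of $M$, depending smoothly on $u\in U$, with $\psi_x=\id$ and
$\psi_u(x)=u$. Lift them to $\dT M$ and conjugate them by $\phi$. We obtain a
family $\{\chi_u\}$ with $\chi_u(\Sigma^x)=\Sigma^u$. The conic Lagrangian which
$\Sigma^x$ sweeps out in $\dT(N\times U)$ is
$\Lambda_U=\Lambda_\phi\cap\dT(N\times U)$: both project diffeomorphically onto
the same submanifold of $\dT N\times U$, and the vanishing of the Liouville form
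determines the remaining coordinates. By Theorem~\ref{th:GKS}, the functor
\[
\Der_{\Lambda_U}(\cor_{N\times U})\to\Der_{\Sigma^x}(\cor_N),
\qquad K\mapsto K_x,
\]
is an equivalence under which simple sheaves correspond. Moreover $K_u$ is the
image of $K_x$ by an autoequivalence of $\Der(\cor_N)$ preserving $\Loc(N)$.
Hence $K_u$ is reduced if $K_x$ is.

Let $K$ correspond to $Q^{\rm red}$. Since $\Lambda_U$ is simply connected, a
shift of $K$ defines an object of $\mathfrak Q(U)$. As $n-1\geq2$,
Propositions~\ref{prop:loops} and~\ref{prop:uniq} show that the sheaves
underlying any two objects of $\mathfrak Q(U)$ are isomorphic. They also show
that the space of automorphisms of $K$ is the discrete group $\cor^\times$,
which maps isomorphically to that of $\mic(K)$. Thus $\mathfrak Q(U)$ is
contractible.

The hypothesis on $x$ is inherited by all points of $U$, hence by all points of
the connected manifold $M$. So $\mathfrak Q$ is contractible on a basis of open
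sets, and $\mathfrak Q(M)$ is contractible. Its objects are reduced
quantizations by Lemma~\ref{le:conv}~(iii).

\smallskip\noindent
(ii) Let $K$ and $K'$ be reduced quantizations. By Theorem~\ref{th:simple} and
the isomorphism $\pi_1(\Lambda_\phi)\simeq\pi_1(M)$, we may twist $K'$ so that
$\mic(K')\simeq\mic(K)$. Apply (i) with $\shm=\mic(K)$ and $Q=K_x$.
\end{proof}

\subsection{Existence of the quantization -- zero Maslov class}

From now on we consider the hypothesis
\begin{equation}\label{hyp:dim}
\left\{\parbox{0.78\textwidth}{either $n\geq4$, or $n=3$ and $\tw M$ is
diffeomorphic to the complement in $\Sph^3$ of a closed proper subset, possibly
empty, of a great circle.}\right.
\end{equation}
All compact $3$-manifolds satisfy it, by Lemma~\ref{le:three}.

\begin{lemma}\label{le:exist}
Assume \eqref{hyp:dim} and that the Maslov class of $\Lambda_\phi$ is zero.
Then $\phi$ has a reduced quantization. For each such $K$ there is a reduced
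quantization $K'$ of $\phi^{-1}$ with $K'\circ K\simeq\Pi_M$ and
$K\circ K'\simeq\Pi_N$.
\end{lemma}
\begin{proof}
(a) On $\Lambda_\phi$ we have $T\Lambda_\phi\simeq TM\oplus TM$ and
$T(N\times M)=TN\oplus TM$. The Maslov class reduces modulo $2$ to
$w_1(M)+w_1(N)$, so $w_1(M)=w_1(N)$ there. Lemma~\ref{le:wu} then gives
$w_2(M)=w_2(N)$. By Theorem~\ref{th:simple} there are simple sections along
$\Lambda_\phi$, over $\Z$ and over $\cor$. They lift to $\Lambda_{\tw\phi}$.

\smallskip\noindent
(b) Choose a complete analytic metric on $\tw M$ and a point $\tilde x$, with
image $x$ in $M$. If $n=3$, choose them so that \eqref{hyp:conj} holds
(Lemma~\ref{le:three}). Proposition~\ref{prop:loops} gives $({\rm H}_3)$ for
$\Sigma^{\tilde x}$. By Theorem~\ref{th:leg} there is a sheaf $\tw Q$ of
$\Z$-modules on $\tw N$ which is simple along
$\dSS(\tw Q)=\Sigma^{\tilde x}$.

The covering $p\colon\tw N\to N$ maps $\Sigma^{\tilde x}$ bijectively onto
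$\Sigma^x$. Locally on $N$, the sheaf $p_!\tw Q$ is the sum of the restrictions
of $\tw Q$ to the sheets, and all but finitely many of these are local systems.
Hence $Q=p_!\tw Q\otimes^{\rm L}_\Z\cor$ is simple along $\dSS(Q)=\Sigma^x$.
Proposition~\ref{prop:glue}~(i) gives a reduced quantization of $\phi$.

\smallskip\noindent
(c) The same argument applies to $a\circ\phi\circ a$, whose Lagrangian is
$\Lambda_\phi^a$. Exchanging the factors of $N\times M$, we obtain a reduced
quantization $K''$ of $\phi^{-1}$. By Lemma~\ref{le:conv}, a convolution of
reduced quantizations is a reduced quantization. The kernels $\Pi_M$ and
$\Pi_N$ are units for this operation, since for instance the cone of
$K\circ\Pi_M\to K$ is a local system. By Proposition~\ref{prop:glue}~(ii),
$K''\circ K$ is a twist of $\Pi_M$ and $K\circ K''$ is a twist of $\Pi_N$. So
one twist of $K''$ is a left inverse of $K$ and another is a right inverse. By
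associativity they are isomorphic.
\end{proof}

\subsection{Existence of the quantization -- general case}

As in \cite{Gu}, we deduce the vanishing of the Maslov class from a
quantization on a covering.

\begin{proposition}\label{prop:maslov}
Assume \eqref{hyp:dim}. Then the Maslov class of $\Lambda_\phi$ is zero.
\end{proposition}
\begin{proof}
(a) Let $X$ be a simply connected $n$-manifold, $g$ a diffeomorphism of $X$
without fixed point and $\gamma$ the constant sheaf on its graph. We claim that
the first non-zero cohomology group of $\RHom(\Pi_X,\gamma)$ is in degree $n-1$.

Set $P=P(\cor_\Delta)$, as in \eqref{eq:red}. For $L\in\Loc(X\times X)$ we have
\[
\Hom(P,L)\simeq\Hom(\cor_\Delta,L)\simeq H^{-n}(\Delta;L).
\]
Taking $L=\tau^{>-n}P$, we get $P\in\Der^{\leq-n}$. Taking for $L$ the constant
sheaves in degree $-n$, we get $H^{-n}(P)\simeq\cor_{X\times X}$. Since
$\cor_\Delta$ and $\gamma$ have disjoint supports,
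$\RHom(\Pi_X,\gamma)\simeq\RHom(P,\gamma)[1]$. The claim follows.

\smallskip\noindent
(b) The manifold $\Lambda_{\tw\phi}$ is simply connected. By
Lemma~\ref{le:exist}, $\tw\phi$ has a reduced quantization $K$, with an inverse
$K'$. Let $g\neq1$ be an element of $\pi_1(\Lambda_\phi)$, and let $\gamma_M$,
$\gamma_N$ be the kernels of its actions on $\tw M$, $\tw N$. The sheaf
$(g\times g)_*K$ is a reduced quantization of $\tw\phi$, hence isomorphic to
$K[d]$ for some $d$. In other words,
\[
\gamma_N\circ K\simeq K\circ\gamma_M[d].
\]
By Theorem~\ref{th:simple}, $d$ is the Maslov index of $g$ up to sign.

Left convolution with $K$ is fully faithful on the kernels $A$ such that
$\Pi_{\tw M}\circ A\to A$ is an isomorphism, an inverse being given by $K'$.
Hence
\[
\RHom(K,K\circ\gamma_M)\simeq\RHom(\Pi_{\tw M},\Pi_{\tw M}\circ\gamma_M)
\simeq\RHom(\Pi_{\tw M},\gamma_M).
\]
In the same way, $\RHom(K,\gamma_N\circ K)\simeq\RHom(\Pi_{\tw N},\gamma_N)$.
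These two complexes differ by the shift $[d]$, and by (a) both start in degree
$n-1$. Therefore $d=0$.
\end{proof}

\begin{theorem}\label{th:main}
Let $M$ and $N$ be connected manifolds and let $\phi\colon\dT M\to\dT N$ be a
homogeneous symplectic isomorphism. Assume \eqref{hyp:dim}; for example, assume
that $\dim M\geq4$ or that $M$ is compact of dimension $3$.
\bnum
\item There is a sheaf $K$ on $N\times M$ with $\dSS(K)=\Lambda_\phi$ which is
simple along $\Lambda_\phi$.
\item For such a $K$, the sheaf $K^{\rm red}$ is unique up to isomorphism and
twist.
\item For such a $K$, the functor $K\circ\cdot$ induces an equivalence
\[
\Der(\cor_M)/\Loc(M)\simeq\Der(\cor_N)/\Loc(N),
\]
and $\dSS(K\circ F)=\phi(\dSS(F))$ for all $F\in\Der(\cor_M)$.
\item If $M$ is compact, $K$ can be chosen in $\Der^{\rm b}(\cor_{N\times M})$.
\enum
\end{theorem}
\begin{proof}
Part (i) follows from Lemma~\ref{le:exist} and Proposition~\ref{prop:maslov},
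and (ii) is Proposition~\ref{prop:glue}~(ii).

\smallskip\noindent
(iii) By Lemma~\ref{le:conv}~(i), $K$ and $K^{\rm red}$ induce the same functor
between the quotients, while $\Pi_M$ and $\Pi_N$ induce the identity functors.
The kernel $K'$ of Lemma~\ref{le:exist} thus gives an inverse. The equality of
microsupports follows by applying Lemma~\ref{le:conv}~(i) to $K$ and to $K'$.

\smallskip\noindent
(iv) It is enough to show that $H^j(K)$ is locally constant for large $|j|$,
since a truncation of $K$ is then a bounded quantization. Consider a chart
$\Omega\simeq\R^{2n}$ of $N\times M$. By Sard's theorem, for almost all
$z\in\Omega$ the graph of the differential of $|\cdot-z|^2$ is transverse to
$\Lambda_\phi$. Let $B\subset B'$ be open balls centered at such a point. By
microlocal Morse theory \cite[\S\S 5.4, 7.5]{KS}, the cone of
$\rsect(B';K)\to\rsect(B;K)$ is a finite iterated extension of complexes
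$\cor[d]$. Each $d$ is determined by an inertia index and by the shift of $K$ at
a point of $\Lambda_\phi$. As $\Lambda_\phi$ is compact at infinity, $|d|$ is
bounded by a constant $D$ depending only on $K$. Letting $B'$ exhaust $\Omega$,
we get $H^j(\Omega;K)\simeq H^j(B;K)$ for $|j|>D+2$. The balls $B$ form a basis
of the topology, so $H^j(K)$ is constant on $\Omega$.
\end{proof}

\begin{corollary}\label{cor:family}
Assume \eqref{hyp:dim}. Let $\{\phi_t\}_{t\in I}$ be any smooth family of
homogeneous symplectic isomorphisms $\dT M\to\dT N$, where $I$ is an open
interval with $0\in I$, and let $\Lambda\subset\dT(N\times M\times I)$ be the
associated conic Lagrangian. Then $\Lambda$ is the microsupport, outside the
zero-section, of a simple sheaf. More precisely, each quantization $K_0$ of
$\phi_0$ extends uniquely to an object of
$\Der_\Lambda(\cor_{N\times M\times I})$.
\end{corollary}
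\begin{proof}
Let $E$ be the kernel which Theorem~\ref{th:GKS} attaches to
$\{\phi_t\circ\phi_0^{-1}\}$. Convolution with $E$ relatively to $I$ identifies
$\Der_{\Lambda_{\phi_0}\times T^*_II}(\cor_{N\times M\times I})$ with
$\Der_\Lambda(\cor_{N\times M\times I})$. The objects of the first category are
constant along $I$. Hence the only extension of $K_0$ is $E\circ K_0$.
\end{proof}

\subsection{A transformation with no invertible quantization}

\begin{proposition}\label{prop:counter}
Let $\cor$ be a field, $n\geq3$ and $M=\Sph^{n-1}\times\Sph^1$. There is a
homogeneous symplectic automorphism $\phi$ of $\dT M$ such that, for every
quantization $K$ of $\phi$,
\bnum
\item some stalk of $K$ has infinite-dimensional total cohomology,
\item $K\circ\cdot$ is not an autoequivalence of $\Der(\cor_M)$.
\enum
\end{proposition}
\begin{proof}
We perform a Dehn twist of $T^*\Sph^{n-1}$ on one half of $\dT M$. Denote by
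$(q,t;\xi,\tau)$ the points of $T^*M$ and give $\Sph^{n-1}$ its round metric.
Choose a smooth even function $H$ on $\R$ with $H''>0$ on $]-1,1[$ and
$H(r)=\pi r$ for $r\geq1$. On $\{\tau>0\}$, let $\phi$ be the time-one flow of
$\tau H(|\xi|/\tau)$ followed by the lift of $q\mapsto-q$. The geodesic flow at
time $\pi$ is the lift of $q\mapsto-q$, so $\phi$ is the identity where
$|\xi|\geq\tau$. We extend it by the identity to $\dT M$.

Let $x=(q_0,t_0)$. The map $\xi\mapsto-\exp_{q_0}(H'(|\xi|)\xi/|\xi|)$ is a
diffeomorphism from the open unit ball onto $\Sph^{n-1}\setminus\{q_0\}$. Hence,
over $\{q\neq q_0\}$, the Lagrangian $\Sigma^x$ is one half of the conormal
bundle to the graph of a map $\Sph^{n-1}\setminus\{q_0\}\to\Sph^1$.

\smallskip\noindent
(i) Fix $q\neq q_0$. The circle $\{q\}\times\Sph^1$ crosses this graph exactly
once. On the rest of the circle $K_x$ is constant, with some stalk $V$. Since
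$K_x$ is simple along $\Sigma^x$, its stalks on the two sides of the graph fit
in a triangle $V\to V\to\cor[d]\tone$. If $V$ had finite-dimensional total
cohomology, the Euler characteristics would give $\chi(V)=\chi(V)\pm1$.

\smallskip\noindent
(ii) On the category $\mathcal C=\Der_{\dT_xM}(\cor_M)$, each stalk functor is
given by the sections on a fixed ball. It commutes with limits and colimits, so
it is corepresented by a compact object. These objects generate $\mathcal C$.
It follows that $\RHom(C,\cor_{\{x\}})$ has finite-dimensional total cohomology
for every compact object $C$ of $\mathcal C$.

Let $y$ be a point of $\{q\}\times\Sph^1$ outside the graph. For
$F\in\mathcal C$, the sheaf $K\circ F$ is constant on a fixed ball around $y$.
If $K\circ\cdot$ were an equivalence, the functor $F\mapsto(K\circ F)_y$ would
therefore commute with limits and colimits on $\mathcal C$, and would be
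corepresented by a compact object. Its value on $\cor_{\{x\}}$ is $V$, which
contradicts (i).
\end{proof}

\begin{remark}
Theorem~\ref{th:main}~(ii) fails for $n=2$. Take $\cor=\Z$ and $M=\R^2$, and
extend by zero the local system of rank one with monodromy $-1$ on the
complement of the diagonal. This is a quantization of the identity whose
microlocalization is not a shift of $\mic(\cor_\Delta)$.
\end{remark}

\section{Applications to cosphere bundles}

Microsupports and Maslov classes are defined by means of the projection
$S^*M\to M$. The next statements show that they depend only on the cooriented
contact structure. We keep the hypotheses of Theorem~\ref{th:main}.

\begin{corollary}
For every closed conic subset $S$ of $\dT M$ there is an equivalence
\[
\Der_S(\cor_M)/\Loc(M)\simeq\Der_{\phi(S)}(\cor_N)/\Loc(N).
\]
The set $S$ is of the form $\dSS(F)$ for a sheaf $F$ on $M$ if and only if
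$\phi(S)$ is of the form $\dSS(G)$ for a sheaf $G$ on $N$.
\end{corollary}
\begin{proof}
Both assertions follow from Theorem~\ref{th:main}~(iii).
\end{proof}

\begin{corollary}
For every conic Lagrangian submanifold $S$ of $\dT M$, the map $\phi$ identifies
the Maslov classes of $S$ and $\phi(S)$.
\end{corollary}
\begin{proof}
Their difference is the restriction to $S$ of the relative Maslov class of the
two vertical Lagrangian distributions on $\dT M\simeq\dT N$. Up to sign, this is
the Maslov class of $\Lambda_\phi$, which is zero by
Proposition~\ref{prop:maslov}.
\end{proof}

\appendix
\section{Appendix: two geometrical lemmas}

\subsection{The second Wu class}

In this subsection cohomology has coefficients in $\Z/2\Z$. For an $n$-manifold
$M$, the Wu class $v_2(M)=w_2(M)+w_1(M)^2$ is characterized by
$\mathrm{Sq}^2y=v_2(M)\,y$ for all $y\in H^{n-2}_c(M)$.

\begin{lemma}\label{le:wu}
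Let $M$ and $N$ be connected manifolds of dimension $n\geq3$ whose cosphere
bundles are identified, by diffeomorphisms, with the same manifold $Y$. Then
$v=v_2(M)$ and $v'=v_2(N)$ have the same image in $H^2(Y)$.
\end{lemma}
\begin{proof}
If $n=3$, both classes are zero. Let $n\geq4$. By the Gysin sequence, $M$, $N$
and $Y$ have the same cohomology in degrees $\leq n-2$, with or without compact
supports. For $y\in H_c^{n-2}(Y)$, the class $\mathrm{Sq}^2y+vy$ vanishes on
$M$, hence on $Y$. It suffices to show that it vanishes on $N$. This is clear if
$H^n_c(N)\to H^n_c(Y)$ is injective, which holds unless $N$ is compact with odd
Euler characteristic. By symmetry we may assume that both $M$ and $N$ are
compact with odd Euler characteristic. Then $n$ is even.

Glue the two disc bundles along $Y$ to get a compact $2n$-manifold $Z$. It has
the same cohomology as $M$ and $N$ in degrees $\leq n-2$. The exact sequence of
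the pair $(Z,N)$ gives $\dim H^n(Z)\leq2$. The submanifolds $M$ and $N$ are
disjoint and have odd self-intersections, so their dual classes form an
orthonormal basis of $H^n(Z)$. Thus
\begin{equation}\label{eq:form}
(cc')[Z]=c[M]\,c'[M]+c[N]\,c'[N]\qquad\text{for }c,c'\in H^n(Z).
\end{equation}

Suppose $n\geq6$. Since $TZ|_M\simeq TM\oplus TM$, the fourth Wu class of $Z$
is $v^2$. For $y\in H^{n-2}(Z)$ we get
$(\mathrm{Sq}^2y)^2=\mathrm{Sq}^4(y^2)=v^2y^2$. Hence $c=\mathrm{Sq}^2y+vy$
satisfies $c^2=0$. As $c[M]=0$, \eqref{eq:form} gives $c[N]=0$.

Suppose $n=4$. For $y\in H^2(Z)$, apply \eqref{eq:form} to both sides of
$(vy)(vy)=v^2\cdot y^2$. Since $(vy)[M]=y^2[M]$, $v^2[M]=\chi(M)=1$ and
$y^2[N]=(v'y)[N]$, we obtain $(vy)[N]=v^2[N]\cdot(v'y)[N]$. Hence
$v=v^2[N]\,v'$. As $v\neq0$, this gives $v=v'$.
\end{proof}

\subsection{Metrics in dimension three}

\begin{lemma}\label{le:three}
Let $\Gamma$ be a great circle of $\Sph^3$.
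\bnum
\item If $C$ is a closed proper subset of $\Gamma$, then $\Sph^3\setminus C$
has a complete analytic metric for which the points of $\Gamma\setminus C$
satisfy \eqref{hyp:conj}.
\item The universal covering of a compact connected $3$-manifold is
diffeomorphic to $\Sph^3\setminus C$ for such a set $C$.
\enum
\end{lemma}
\begin{proof}
(i) If $C$ is empty, take the round metric $g_0$. Otherwise let $\Sph^2$ be a
great sphere containing $\Gamma$. By uniformization, the connected surface
$S=\Sph^2\setminus C$ has a complete conformal metric $e^{2u}g_0$ of constant
curvature $\leq0$, invariant under the reflection in $\Gamma$. Extend $u$ to a
function on $\Sph^3\setminus C$ invariant under the group $O(2)$ which fixes
$\Gamma$ pointwise. Since $u$ is analytic and even, the metric $e^{2u}g_0$ is
analytic. It is complete, because the quotient map by $O(2)$ onto a closed half
of $S$ is proper and does not increase lengths.

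A geodesic issued from $x\in\Gamma\setminus C$ stays in the fixed set of a
reflection of $O(2)$, that is, in a copy of $S$. Suppose that it is a
non-constant loop. It is not tangent to $\Gamma$, since the components of
$\Gamma\setminus C$ are geodesic lines. If it did not meet $\Gamma$ at an
intermediate time, it would lie in the union of $\{x\}$ and an open hemisphere.
It would then be contractible in $S$, which is impossible in non-positive
curvature. So it meets $\Gamma$ at an intermediate time. The infinitesimal
rotation around $\Gamma$ gives a non-zero Jacobi field vanishing at that time
and at the origin.

\smallskip\noindent
(ii) By the prime decomposition and Perelman's geometrization theorem
\cite{MT}, the universal covering is a connected sum, along a tree, of copies of
$\Sph^3$ and $\R^3$. It is therefore exhausted by compact submanifolds, each of
which is a $3$-sphere with finitely many open balls removed. Embed them
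successively in $\Sph^3$ so that the complementary balls are round, centered on
$\Gamma$, and of radii tending to zero. The complement of the image is a closed
proper subset of $\Gamma$.
\end{proof}

\end{document}
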